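# Tree Counterexamples for Two-Party Protocols: LOCC and Quasiconvex Hulls Are Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study protocols in which two components take turns splitting their local states at random. We first show that, when one component is one-dimensional, failure to reach a finite target is witnessed by a finite *stochastic tree* of linear inequalities. We then use these trees to settle two decision problems. It is undecidable whether a quantum instrument can be implemented by local operations and classical communication (LOCC) with unboundedly many rounds, exactly or in the limit, even if one party holds a single qubit. The same holds for approximate LOCC conversion of four-party states. Finally, the quasiconvex and rank-one convex hulls of a finite set of rational matrices can be undecidable, and need not be semialgebraic.

## 1 Introduction

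LOCC is the standard model of what separated parties can do to a shared quantum system [8]. Its two basic questions are whether a given operation can be implemented and whether one given state can be converted into another. Some operations need unboundedly many rounds, and others can only be approximated [8]. To our knowledge, it has been open whether either question is decidable when the number of rounds is unrestricted.

A protocol between two parties is a tree. At each node, one party randomly splits its own local state while the other's stays fixed. This is captured by the following rule and its mirror image.

$$
\frac{1:\ (u,v_1)\text{ can be completed}\qquad 2:\ (u,v_2)\text{ can be completed}}{(u,\ \theta v_1+(1-\theta)v_2)\text{ can be completed}}\quad(\text{Split})
$$

The same rule describes layered microstructure in the calculus of variations. There, the quasiconvex hull of a finite set of matrices is the set of average deformations available at zero energy to a material with those energy wells [19]. Computing this hull, or the rank-one convex hull, is a long-studied problem, with exact solutions only in special cases [1,10,14,17,18].

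The main difficulty in both problems is to prove that no protocol works, even in the limit. We use the approach that Komuravelli, Păsăreanu and Clarke [16] developed for probabilistic simulation. They prune a conservative relation towards its greatest fixed point. Each removal is justified by a duality witness, a set violating Hall's condition, and the witnesses are assembled into a finite stochastic tree. We do the same with Farkas witnesses (Section 3). The resulting tree yields a continuous separating function, so it also rules out limits of protocols.

We then show that a finite target on five levels can encode any linear system that switches between two matrices (Section 4). This gives the following results.

- LOCC implementability is undecidable for instruments on $\mathbb C^{93}\otimes\mathbb C^2$ with diagonal product Kraus operators. Approximate conversion of a four-party pure state into a mixed state is undecidable too (Section 5).
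- Some fixed finite set of rational $2\times n$ matrices has undecidable quasiconvex and rank-one convex hulls. For $n=12$ these hulls can already fail to be semialgebraic (Section 6).

**Other Related Work.** Bi-convex separation is due to Aumann and Hart [2]. The loop in Section 4 is a higher-dimensional version of their four-point configuration, also known as Tartar's square. Exact hull algorithms exist for coordinate directions [17] and for finitely many directions in the plane [10]. Hulls of finite sets are finite complexes for separate convexity in $\mathbb R^2\oplus\mathbb R$ [1], and semialgebraic for triangular $2\times2$ matrices [18]. The latter work offers evidence that semialgebraicity fails for more general directional convexity. Our pruning is close to the outer approximations of [1,17].

For LOCC, there are necessary conditions for approximate implementation [4,15] and a search procedure for finite protocols [9]. Conversion of bipartite pure states is characterized by majorization [13,21]. Undecidability is known for resource theories whose free operations are given by generators [23], whereas we treat LOCC itself. The smaller hulls generated by finite trees arise in secure computation [3], and we make no claim about them.

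## 2 Preliminaries

**Splitting Trees.** A *position* is a pair $z=(u,v)\in\mathbb R^a\times\mathbb R$. A real function of positions is *bi-convex* if it is convex in $u$ for each $v$ and convex in $v$ for each $u$. Such functions are continuous, being separately convex.

**Definition 1 (Splitting Tree).** A splitting tree is a finitely branching tree whose nodes carry positions and whose edges carry probabilities. Each inner node is the mean of its children. The children either all share its $v$ (a $u$-split) or all share its $u$ (a $v$-split).

By Jensen's inequality, a bi-convex function at the root of a finite splitting tree is at most its mean over the leaves.

**Definition 2 (Hull).** For a finite set $K$ of positions,
$$K^{bc}=\{z: f(z)\le\max\nolimits_K f\text{ for all bi-convex }f\}.$$

**LOCC.** An *instrument* is a finite family of completely positive maps whose sum preserves trace. In each step of a *protocol*, one party applies an instrument to its own finite-dimensional system and announces the outcome. The step may depend on earlier outcomes. A protocol that halts with probability 1 implements the instrument obtained by grouping its halting histories. We write $\overline{\mathrm{LOCC}}$ for the closure of the set of instruments implemented by finite protocols [8]. A state $\rho$ is *approximately convertible* to $\sigma$ if finite protocols take one copy of $\rho$ arbitrarily close to $\sigma$.

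**Hulls of Matrices.** A continuous $f:\mathbb R^{2\times n}\to\mathbb R$ is *quasiconvex* if $f(X)\le\int_{(0,1)^n}f(X+\nabla\varphi)$ for all $X$ and all smooth compactly supported $\varphi:(0,1)^n\to\mathbb R^2$. It is *rank-one convex* if it is convex along every line whose direction has rank one. The hulls $K^{qc}$ and $K^{rc}$ are defined as in Definition 2 using these two classes.

A *finite laminate* is a probability measure obtained from a Dirac mass by finitely many mean-preserving splittings along rank-one lines. A *laminate* is a weak\* limit of finite laminates supported in a common ball. We use two published facts.

- **(F1)** [19] For compact $K$, we have $K^{rc}\subseteq K^{qc}$. Moreover, $K^{qc}$ is the set of barycenters of homogeneous gradient Young measures supported on $K$.
- **(F2)** [11] A homogeneous gradient Young measure supported on $2\times n$ matrices whose second row has the form $(0,\dots,0,*)$ is a laminate.

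## 3 Counterexamples to Hull Membership

We call $K$ *layered* if $K=\bigcup_{i=1}^N K_i\times\{i\}$, where $N\ge3$ and each $K_i\subset\mathbb R^a$ is finite and non-empty. Let $W=\operatorname{conv}\bigcup_iK_i$.

We maintain a polytope $R_i^n$ that over-approximates the hull at level $i$. For $i\in\{1,N\}$, put $R_i^n=\operatorname{conv}K_i$ for all $n$. For $1<i<N$, put
$$
R_i^0=W,\qquad R_i^{n+1}=\operatorname{conv}\bigl(K_i\cup(R_{i-1}^n\cap R_{i+1}^n)\bigr).\tag{1}
$$

A point outside $R_i^n$ is separated from it by an affine function. The next lemma, proved in the Appendix, passes such a witness to the two neighboring levels.

**Lemma 1.** *Let $P,Q$ be non-empty polytopes and let $\ell$ be affine with $\ell\le0$ on $P\cap Q$. Then $\ell=\frac12(\ell^-+\ell^+)$ for some affine functions with $\ell^-\le0$ on $P$ and $\ell^+\le0$ on $Q$.*

**Definition 3 (Counterexample).** A *witness tree* is a finite tree with nodes labeled $(i,\ell)$, where $\ell$ is affine, such that:

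1. $\ell\le0$ on $K_i$;
2. an inner node has $1<i<N$ and two equally likely children $(i-1,\ell^-)$ and $(i+1,\ell^+)$, with $\ell=\frac12(\ell^-+\ell^+)$;
3. a leaf has $i\in\{1,N\}$, or has $\ell\le0$ on $W$.

It is a *counterexample* to $(u,i)$ if its root is $(i,\ell)$ with $\ell(u)>0$.

**Theorem 1.** *For layered $K$, $u\in\mathbb R^a$ and $1\le i\le N$, the following are equivalent.*

- *(a) $(u,i)\notin K^{bc}$.*
- *(b) $u\notin R_i^n$ for some $n$.*
- *(c) There is a counterexample to $(u,i)$.*
- *(d) Some locally Lipschitz bi-convex $F\ge0$ vanishes on $K$ and has $F(u,i)>0$.*

The full proof is in the Appendix. The tree is built by induction on $n$ using Lemma 1, and $F$ is obtained by taking maxima of its labels level by level.

For rational data, iterating (1) therefore finds a counterexample whenever one exists. The refinement loop of [16] always terminates. We show next that no terminating procedure exists here.

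## 4 Encoding Switched Linear Systems

Let $T_1,T_2$ be rational $k\times k$ matrices and let $S\subset\mathbb R^k$ be a rational polytope with vertex set $V$. For $w=w_1\cdots w_m\in\{1,2\}^*$, write $T_w=T_{w_m}\cdots T_{w_1}$. Define
$$\mathrm{Inv}=\{x: T_wx\in S\text{ for all }w\in\{1,2\}^*\}.$$

**The Target.** Let $a=3k+2$. A vector $u\in\mathbb R^a$ consists of a main block in $\mathbb R^k$ and two side blocks in $\mathbb R\times\mathbb R^k$. The scalar in a side block is its *tag*.

We write $\langle x,t,y\rangle_j$ for the vector with main block $x$, side block $j$ equal to $(t,y)$, and the other side block zero. These vectors form a subspace $U_j$. The intersection $U_1\cap U_2$ consists of the vectors $\langle x\rangle=\langle x,0,0\rangle_j$.

Define affine maps
$$
\alpha_j(x)=\langle0,1,x\rangle_j,\qquad
\beta_j(x)=\langle2x,-1,-T_jx\rangle_j,\qquad
\gamma_j(x)=\langle-x,2,2x\rangle_j .
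$$
They satisfy
$$
\langle x\rangle=\tfrac12\beta_j(x)+\tfrac12\alpha_j(T_jx),\qquad
\alpha_j(x)=\tfrac12\gamma_j(x)+\tfrac12\langle x\rangle.\tag{2}
$$
The layered set $K$ has five levels:
$$
K_1=\alpha_1(V),\quad K_2=\beta_1(V),\quad K_3=\gamma_1(V)\cup\gamma_2(V),\quad K_4=\beta_2(V),\quad K_5=\alpha_2(V).
$$

**Theorem 2.** *$(\langle x\rangle,3)\in K^{bc}$ iff $x\in\mathrm{Inv}$.*

*Proof.* Let $x\in\mathrm{Inv}$. We build an infinite splitting tree $\mathcal T(x)$ rooted at $(\langle x\rangle,3)$. One *cycle* consists of the following splits, each into two equally likely children.

1. Split $v$ to levels 2 and 4. Put $j=1$ at level 2 and $j=2$ at level 4.
2. Split $u$ into $\beta_j(x)$, which stops, and $\alpha_j(T_jx)$.
3. Split $v$ to the adjacent outer level (1 or 5), which stops, and to level 3.
4. Split $u$ into $\gamma_j(T_jx)$, which stops, and $\langle T_jx\rangle$, which starts a new cycle.

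These are valid splits by (2). Since $x,T_jx\in S$, each stopped node lies in the convex hull of the points of $K$ on its level. One more $u$-split sends it to leaves in $K$.

After $m$ cycles, the unfinished nodes have total mass $8^{-m}$ and lie in the compact set $\langle S\rangle\times\{3\}$. So every bi-convex $f$ satisfies $f(\langle x\rangle,3)\le\max_Kf+O(8^{-m})$. Hence $(\langle x\rangle,3)\in K^{bc}$.

For the converse, let $n\ge1$. By (1), $R_2^n\subseteq U_1$ and $R_4^n\subseteq U_2$. Thus $R_2^n\cap R_4^n=\langle Y^n\rangle$ for a convex set $Y^n\subseteq\mathbb R^k$. Every point of $R_3^{n+1}$ has the form
$$\theta_1\gamma_1(q_1)+\theta_2\gamma_2(q_2)+\theta_0\langle y\rangle,$$
a convex combination with $y\in Y^n$ if $\theta_0>0$. Its tags are $2\theta_1$ and $2\theta_2$.

If this point is $\langle x\rangle$, then $\theta_0=1$ and $y=x$. If it is $\alpha_j(x)$, then $\theta_j=\theta_0=\frac12$. Side block $j$ then gives $q_j=x$, and the main block gives $y=q_j$. Therefore
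$$
\langle x\rangle\in R_3^{n+1}\ \text{ or }\ \alpha_j(x)\in R_3^{n+1}\quad\Longrightarrow\quad x\in Y^n.\tag{3}
$$

Now let $x\in Y^{n+2}$. As $\langle x\rangle\in R_2^{n+2}$, we can write
$$\langle x\rangle=\theta\beta_1(q)+(1-\theta)\alpha_1(q'),$$
with $q\in S$, and with $\alpha_1(q')\in R_3^{n+1}$ if $\theta<1$. The tag forces $\theta=\frac12$. The main block gives $q=x$, and the side block gives $q'=T_1x$. By (3), $T_1x\in Y^n$. Level 4 gives the same for $T_2$, so
$$Y^{n+2}\subseteq\{x\in S:\ T_1x,\,T_2x\in Y^n\}.$$

By induction, $x\in Y^{2m+3}$ implies $T_wx\in S$ whenever $|w|\le m$. So if $x\notin\mathrm{Inv}$, then (3) shows that $\langle x\rangle\notin R_3^{2m+4}$ for some $m$. Theorem 1 gives a counterexample to $(\langle x\rangle,3)$, which is therefore outside $K^{bc}$. ∎

The following lemma uses the classical encoding of Post's correspondence problem in probabilistic automata (see [5]). We include a proof in the Appendix.

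**Lemma 2.** *There are fixed rational $T_1,T_2$ with $\|T_j\|_\infty\le1$ and a fixed full-dimensional rational simplex $S$ such that $\mathrm{Inv}\cap\mathbb Q^k$ is $\Pi^0_1$-hard. If the matrices are part of the input, membership in $\mathrm{Inv}$ is undecidable for $k=30$.*

## 5 Undecidability of LOCC

Let $T_1,T_2,S$ be as in Lemma 2, let $x\in\mathbb Q^k$, and put $z_0=(u_0,3)=(\langle x\rangle,3)$. An instrument fixes the weights of its outcomes. We therefore first compute the only weights that $\mathcal T(x)$ can produce.

**Outcome Weights.** Let $b_q$, for $q\in V$, be the affine barycentric coordinates of $S$. Put
$$
\bar x=\tfrac78\sum_w16^{-|w|}T_wx=\tfrac78\Bigl(I-\tfrac{T_1+T_2}{16}\Bigr)^{-1}x .
$$
Assign rational weights $p_z$ to the points $z=(u_z,v_z)$ of $K$ by
$$
\beta_j(q)\mapsto\tfrac27\,b_q(\bar x),\qquad
\alpha_j(q)\mapsto\tfrac17\,b_q(T_j\bar x),\qquad
\gamma_j(q)\mapsto\tfrac1{14}\,b_q(T_j\bar x).
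$$
Summing over $q$ replaces these points by $\beta_j(\bar x)$, $\alpha_j(T_j\bar x)$ and $\gamma_j(T_j\bar x)$, with weights $\frac27$, $\frac17$ and $\frac1{14}$. Substitution then gives, for every $x$,
$$
\sum_zp_z=1,\qquad\sum_zp_zz=z_0,\qquad\sum_zp_z(v_z-3)u_z=0.\tag{4}
$$

Suppose $x\in\mathrm{Inv}$. Then $\mathcal T(x)$ starts a cycle at $\langle T_wx\rangle$ with mass $16^{-|w|}$. For each $j$, steps 2, 3 and 4 stop fractions $\frac14$, $\frac18$ and $\frac1{16}$ of that mass. Since $\sum_w16^{-|w|}=\frac87$ and $b_q$ is affine, $p_z$ is exactly the probability that $\mathcal T(x)$ ends at $z$.

In particular, a negative weight shows that $x\notin\mathrm{Inv}$. This can be tested, so assume from now on that all $p_z\ge0$.

**The Instrument and the States.** Let $d=a+1$. Fix a positive, strictly decreasing rational probability vector in $\mathbb R^d$, with partial sums $s^0_1,\dots,s^0_a$. Let $\lambda(u)\in\mathbb R^d$ have total sum 1 and partial sums $s_i^0+\varepsilon(u-u_0)_i$. Choose a rational $\varepsilon>0$ so small that $\lambda(u)$ is positive and decreasing for all $u\in W$. Put $\mu(v)=(\frac12+\frac v{12},\ \frac12-\frac v{12})$.

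Parties $A,A'$ each hold $\mathbb C^d$, and parties $B,B'$ each hold $\mathbb C^2$. With entrywise division, define
$$
M(u,v)=\operatorname{diag}\Bigl(\tfrac{\lambda(u)}{\lambda(u_0)}\Bigr)^{1/2}\otimes\operatorname{diag}\Bigl(\tfrac{\mu(v)}{\mu(3)}\Bigr)^{1/2}\quad\text{on }AB,
$$
$$
\Psi(u,v)=\sum_i\sqrt{\lambda_i(u)}\,|ii\rangle_{AA'}\ \otimes\ \sum_j\sqrt{\mu_j(v)}\,|jj\rangle_{BB'} .
$$
Then $M(z)\Psi(z_0)=\Psi(z)$. As $\lambda$ and $\mu$ are affine, (4) gives $\sum_zp_zM(z)^2=I$. So the maps
$$\rho\mapsto p_zM(z)\rho M(z),\qquad z\in K,$$
form an instrument $\mathcal J_x$ on $AB$. Finally, let
$$\sigma_x=\sum_zp_z\,|\Psi(z)\rangle\langle\Psi(z)|\otimes|z\rangle\langle z|,$$
where $A$ holds the last register. All matrix entries are square roots of computable rationals.

**Theorem 3.** *The following are equivalent.*

1. *$x\in\mathrm{Inv}$.*
2. *A protocol of $A$ and $B$ that halts with probability 1 implements $\mathcal J_x$.*
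3. *$\mathcal J_x\in\overline{\mathrm{LOCC}}$.*
4. *$\Psi(z_0)$ is approximately convertible to $\sigma_x$ by the four parties.*

*Proof.* **1 ⇒ 2 and 3.** The parties follow $\mathcal T(x)$, whose positions lie in $W\times[1,5]$. For a split $u=\sum_r\theta_ru_r$, party $A$ measures with Kraus operators
$$\sqrt{\theta_r}\,\operatorname{diag}\bigl(\lambda(u_r)/\lambda(u)\bigr)^{1/2}.$$
Their squares sum to the identity because $\lambda$ is affine. Party $B$ performs the $v$-splits in the same way.

At a node with mass $\pi$ and position $z$, the accumulated Kraus operator is $\sqrt\pi M(z)$. The operators $M(z)$ are uniformly bounded, so the protocol survives $m$ cycles with probability $O(8^{-m})$ on every input. The leaves at $z$ have total mass $p_z$. Hence the protocol implements $\mathcal J_x$.

**2 ⇒ 3.** Truncate the protocol, assigning an arbitrary outcome to unfinished histories. Their total probability tends to zero on every input, so the truncations converge to $\mathcal J_x$.

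**3 ⇒ 4.** Apply the approximating protocols to $\Psi(z_0)$ and let $A$ record the outcome.

**4 ⇒ 1.** Suppose $x\notin\mathrm{Inv}$. By Theorems 1 and 2, a counterexample tree gives a locally Lipschitz bi-convex $F\ge0$ that vanishes on $K$ and has $F(z_0)>0$.

We assign a position to every pure state of the four parties. Let $s_i$ be the sum of the $i$ largest eigenvalues of its reduced state on $A$, padding with zeros if needed. Let $t$ be the largest eigenvalue on $B$. Put
$$u_i=(u_0)_i+(s_i-s_i^0)/\varepsilon,\qquad v=12t-6.$$
This map, written $\operatorname{pos}$, is continuous and takes values in a fixed box $\Omega$. It sends $\Psi(z)$ to $z$ for $z\in K\cup\{z_0\}$. For a large constant $c$, the bi-convex function
$$\tilde F(u,v)=F(u,v)+c\,(u_1+\dots+u_a+v)$$
is non-decreasing in every coordinate on $\Omega$.

Take a finite protocol, and let $A$ measure and discard the register at the end. Refine every outcome into single Kraus operators, which does not change the output. Each node then carries a product of a pure state on $AA'$ and a pure state on $BB'$.

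If $A$ or $A'$ measures, then $v$ is unchanged. The reduced state of the other member of the pair is the mean of its reduced states at the children. Both members have the same non-zero spectrum, and the sum of the $i$ largest eigenvalues is convex. So $u\le\sum_r\theta_ru_r$ coordinatewise, as in [13,21]. By monotonicity and convexity,
$$\tilde F(u,v)\le\sum_r\theta_r\tilde F(u_r,v).$$
The argument for $B$ and $B'$ is symmetric. Thus, if the leaves have probabilities $\pi_r$ and states $\Psi_r$,
$$
\tilde F(z_0)\le\sum_r\pi_r\,G(\Psi_r),\qquad\text{where }G=\tilde F\circ\operatorname{pos}.\tag{5}
$$

Now let the outputs of a sequence of protocols converge to $\sigma_x$. Fix $z\in K$, and let $r$ range over the leaves with register value $z$. Then
$$\sum_r\pi_r|\Psi_r\rangle\langle\Psi_r|\ \to\ p_z|\Psi(z)\rangle\langle\Psi(z)|.$$
Hence $\sum_r\pi_r\to p_z$ and $\sum_r\pi_r\bigl(1-|\langle\Psi(z)|\Psi_r\rangle|^2\bigr)\to0$.

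The function $G$ is continuous and ignores global phases. By compactness, for each $\delta>0$ there is a constant $c_\delta$ such that all unit vectors $\Psi$ satisfy
$$|G(\Psi)-\tilde F(z)|\le\delta+c_\delta\bigl(1-|\langle\Psi(z)|\Psi\rangle|^2\bigr).$$
So these leaves contribute $p_z\tilde F(z)$ to (5) in the limit, and
$$\tilde F(z_0)\le\sum_zp_z\tilde F(z).$$
The linear terms cancel by (4). This leaves $F(z_0)\le\sum_zp_zF(z)=0$, a contradiction. ∎

Lemma 2 with $k=30$ gives $d=93$ and $|K|=186$, and hence the following.

**Corollary 1.** *For instruments on $\mathbb C^{93}\otimes\mathbb C^2$ with 186 outcomes, each having one diagonal product Kraus operator, both membership in $\overline{\mathrm{LOCC}}$ and implementability by an almost surely halting protocol are undecidable. Approximate convertibility of a four-party pure state into a mixed state is undecidable in fixed dimension.*

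## 6 Undecidability of Quasiconvex Hulls

Let $n=a+1$ and embed positions as $2\times n$ matrices by
$$
\iota(u,v)=\begin{pmatrix}u_1&\cdots&u_a&0\\0&\cdots&0&v\end{pmatrix}.
$$
This matrix has rank at most one exactly when $u=0$ or $v=0$. The next lemma follows from (F1), (F2) and a penalization argument of Šverák [24]. Its proof is in the Appendix.

**Lemma 3.** *For every finite set $K$ of positions, $\iota(K^{bc})=\iota(K)^{rc}=\iota(K)^{qc}$.*

**Theorem 4.** *There is a fixed finite set of rational $2\times n$ matrices whose quasiconvex and rank-one convex hulls coincide and have a $\Pi^0_1$-hard membership problem for rational matrices. If the set is part of the input, membership is undecidable for sets of 186 matrices of size $2\times93$.*

*Proof.* By Theorem 2 and Lemma 3, $\iota(\langle x\rangle,3)$ belongs to either hull iff $x\in\mathrm{Inv}$. Apply Lemma 2. ∎

Semialgebraicity fails in a much smaller dimension, even if arbitrary real coefficients are allowed.

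**Theorem 5.** *There is a finite set of rational $2\times12$ matrices whose quasiconvex and rank-one convex hulls are not semialgebraic.*

*Proof.* Take $k=3$, $T_1=T_2=\operatorname{diag}(1,\frac12,\frac14)$ and
$$S=\{x\in[-1,1]^3:\ x_1-2x_2+x_3\ge0\}.$$
For $0<t\le1$, let $x(t)=(\frac{99}{100}t^2,\,t,\,1)$. Then $x(t)\in\mathrm{Inv}$ iff
$$(t-2^{-m})^2\ge t^2/100\quad\text{for all }m\ge0.$$
This fails when $t=2^{-j}$. It holds when $t=\frac34\,2^{-j}$, because the nearest power of two is then at distance $t/3$.

By Theorem 2 and Lemma 3, the set of $t\in(0,1]$ with $\iota(\langle x(t)\rangle,3)$ in the hull has infinitely many connected components. The preimage of a semialgebraic set under a polynomial curve has only finitely many. ∎

## 7 Conclusion and Future Work

We characterized failure of two-party splitting by finite stochastic trees. These trees allowed us to transfer undecidability to limits of LOCC protocols and to quasiconvex hulls.

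Our results do not cover exact implementation in a finite but unspecified number of rounds, or state conversion between only two parties. We have also not optimized the dimensions. The physically central cases of two qubits and of $2\times2$ or $3\times3$ matrices appear to need different constructions.

## References

1. P. Angulo, C. García-Gutiérrez. The 2+1-convex hull of a finite set. arXiv preprint.
2. R. Aumann, S. Hart. Bi-convexity and bi-martingales. Israel J. Math. 54, 1986.
3. S. Basu, H. Khorasgani, H. Maji, H. Nguyen. Geometry of secure two-party computation. FOCS 2022.
4. C. Bennett et al. Quantum nonlocality without entanglement. Phys. Rev. A 59, 1999.
5. V. Blondel, V. Canterini. Undecidable problems for probabilistic automata of fixed dimension. Theory Comput. Syst. 36, 2003.
6. S. Boyd, L. Vandenberghe. *Convex Optimization*. Cambridge University Press, 2004.
7. A. Schrijver. *Theory of Linear and Integer Programming*. Wiley, 1986.
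8. E. Chitambar, D. Leung, L. Mančinska, M. Ozols, A. Winter. Everything you always wanted to know about LOCC (but were afraid to ask). Commun. Math. Phys. 328, 2014.
9. S. Cohen. When a quantum measurement can be implemented locally, and when it cannot. Phys. Rev. A 84, 2011.
10. V. Franěk, J. Matoušek. Computing D-convex hulls in the plane. Comput. Geom. 42, 2009.
11. T. Harris, B. Kirchheim, C.-C. Lin. Two-by-two upper triangular matrices and Morrey's conjecture. Calc. Var. PDE 57, 2018.
12. J. Hopcroft, J. Ullman. *Introduction to Automata Theory, Languages, and Computation*. Addison-Wesley, 1979.
13. D. Jonathan, M. Plenio. Minimal conditions for local pure-state entanglement manipulation. Phys. Rev. Lett. 83, 1999.
14. B. Kirchheim, S. Müller, V. Šverák. Studying nonlinear PDE by geometry in matrix space. In *Geometric Analysis and Nonlinear Partial Differential Equations*, Springer, 2003.
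15. M. Kleinmann, H. Kampermann, D. Bruß. Asymptotically perfect discrimination in the local-operation-and-classical-communication paradigm. Phys. Rev. A 84, 2011.
16. A. Komuravelli, C. Păsăreanu, E. Clarke. Assume-guarantee abstraction refinement for probabilistic systems. CAV 2012.
17. J. Matoušek, P. Plecháč. On functional separately convex hulls. Discrete Comput. Geom. 19, 1998.
18. C. Meroni, B. Raiţă. Semialgebraic rank-one convex hulls: 2×2 triangular matrices and beyond. Preprint, 2025.
19. S. Müller. Variational models for microstructure and phase transitions. Lecture Notes in Math. 1713, 1999.
20. T. Neary. Undecidability in binary tag systems and the Post correspondence problem for five pairs of words. STACS 2015.
21. M. Nielsen. Conditions for a class of entanglement transformations. Phys. Rev. Lett. 83, 1999.
22. P. Pedregal. Laminates and microstructure. European J. Appl. Math. 4, 1993.
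23. M. Scandi, J. Surace. Undecidability in resource theory: can you tell resource theories apart? Phys. Rev. Lett. 127, 2021.
24. V. Šverák. Rank-one convexity does not imply quasiconvexity. Proc. Roy. Soc. Edinburgh A 120, 1992.

## Appendix

### A Proof of Lemma 1

Write $P=\{u:g_j(u)\le0\text{ for all }j\}$ and $Q=\{u:h_j(u)\le0\text{ for all }j\}$, with $g_j,h_j$ affine.

If $P\cap Q\ne\emptyset$, the affine form of Farkas' lemma [7] gives
$$\ell=\sum_j\xi_jg_j+\sum_j\eta_jh_j-c,\qquad \xi_j,\eta_j,c\ge0.$$
Take $\ell^-=2(\sum_j\xi_jg_j-c)$ and $\ell^+=2\sum_j\eta_jh_j$.

Otherwise, strict separation [6] gives an affine $g$ with $g\le-1$ on $P$ and $g\ge1$ on $Q$. Take $\ell^-=\ell+cg$ and $\ell^+=\ell-cg$, where $c=\max_{P\cup Q}|\ell|$. ∎

### B Proof of Theorem 1

**(a) ⇒ (b).** We prove the contrapositive. Let $f$ be bi-convex, and put
$$e_i^n=\max\Bigl(0,\ \max_{u'\in R_i^n}f(u',i)-\max_Kf\Bigr).$$
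Convexity in $u$ gives $e_1^n=e_N^n=0$. For $1<i<N$, convexity in $v$ bounds $f(\cdot,i)$ on $R_{i-1}^n\cap R_{i+1}^n$. Convexity in $u$ extends the bound to $R_i^{n+1}$, so
$$e_i^{n+1}\le\tfrac12(e_{i-1}^n+e_{i+1}^n).$$
Hence $e_i^n$ is at most $\max_je_j^0$ times the probability that a fair random walk from $i$ avoids $\{1,N\}$ for $n$ steps. This tends to zero. So $u\in\bigcap_nR_i^n$ implies $f(u,i)\le\max_Kf$.

**(b) ⇒ (c).** We show by induction on $n$ that $(i,\ell)$ is the root of a witness tree whenever $\ell\le0$ on $R_i^n$.

If $n=0$ or $i\in\{1,N\}$, a single leaf suffices. Otherwise, $\ell\le0$ on $K_i$ and on $R_{i-1}^{n-1}\cap R_{i+1}^{n-1}$. Split $\ell$ by Lemma 1 and attach the two trees given by the induction hypothesis.

Finally, if $u\notin R_i^n$, choose $\ell$ with $\ell\le0$ on $R_i^n$ and $\ell(u)>0$.

**(c) ⇒ (d).** For each level $j$, let $f_j$ be the pointwise maximum of

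- the zero function,
- all labels $\ell$ of nodes at level $j$, and
- all labels $\ell$ of leaves at levels other than $1$ and $N$.

Each $f_j$ is convex, piecewise affine and non-negative. It vanishes on $K_j$ by conditions 1 and 3 of Definition 3.

For $1<j<N$, we claim that $2f_j\le f_{j-1}+f_{j+1}$. Consider a function in the maximum defining $f_j$. If it is zero or the label of a leaf at an inner level, it also occurs in both neighboring maxima. Otherwise it labels an inner node, and condition 2 applies. This proves the claim.

Define $F(\cdot,j)=f_j$ and interpolate linearly in $v$ between consecutive levels. Put $F(\cdot,v)=(2-v)f_1$ for $v\le1$, and $F(\cdot,v)=(v-N+1)f_N$ for $v\ge N$.

For fixed $v$, this is a non-negative combination of convex functions. For fixed $u$, its successive slopes are
$$-f_1\le f_2-f_1\le\dots\le f_N-f_{N-1}\le f_N.$$
So $F$ is bi-convex. It is also non-negative, locally Lipschitz and zero on $K$. The label at the root shows that $F(u,i)>0$.

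**(d) ⇒ (a)** is immediate. ∎

### C Proof of Lemma 2

Apply the textbook reduction to the modified Post correspondence problem [12] to a universal Turing machine. Only the first pair of words depends on the machine's input. We obtain fixed pairs $(g_1,h_1),\dots,(g_r,h_r)$ of words over $\{1,2\}$ for which the following problem is $\Sigma^0_1$-hard: given $(g_0,h_0)$, decide whether
$$g_0g_{i_1}\cdots g_{i_m}=h_0h_{i_1}\cdots h_{i_m}$$
for some $m\ge0$ and $i_1,\dots,i_m\in\{1,\dots,r\}$.

Read words as base-3 numerals, which is injective. Encode a pair of words with values $\xi,\eta$ by
$$\bigl((\xi-\eta)^2-1,\ \xi^2,\ \eta^2,\ \xi,\ \eta,\ 1\bigr).$$
The first coordinate is negative iff the words are equal. The six entries form a basis of the polynomials of degree at most two in $\xi,\eta$. Appending $(g_i,h_i)$ is an affine substitution in $\xi,\eta$, so it acts on the encoding by a rational $6\times6$ matrix $C_i$.

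Let $k=6r$, and view $\mathbb R^k$ as $r$ blocks of size six. Let $T_1$ shift the blocks cyclically. Let $T_2$ apply $C_i$ to block $i$ for each $i$, and put the sum in block 1, with zeros elsewhere. Let $x$ hold the encoding of $(g_0,h_0)$ in block 1, with zeros elsewhere.

Each $T_wx$ has one non-zero block, which encodes an extension of $(g_0,h_0)$. Every extension occurs in block 1 for some $w$. So a solution exists iff some $T_wx$ has a negative first coordinate.

Multiply $T_1$, $T_2$ and $x$ by small positive rationals so that their $\infty$-norms are at most 1. Signs are unaffected, and all $T_wx$ now lie in $[-1,1]^k$. Take the simplex
$$S=\Bigl\{y:\ y_1\ge0,\ \ y_i\ge-1\ (2\le i\le k),\ \ \sum\nolimits_iy_i\le k\Bigr\}.$$
A point of $[-1,1]^k$ lies in $S$ iff its first coordinate is non-negative. Hence $x\in\mathrm{Inv}$ iff there is no solution.

For the second claim, Post's problem is undecidable with five pairs [20]. Trying each pair as $(g_0,h_0)$ reduces it to five instances with $r=5$, that is, $k=30$. ∎

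### D Proof of Lemma 3

If $f$ is rank-one convex, then $f\circ\iota$ is bi-convex. With (F1), this gives
$$\iota(K^{bc})\subseteq\iota(K)^{rc}\subseteq\iota(K)^{qc}.$$

Conversely, let $X\in\iota(K)^{qc}$. By (F1) and (F2), $X$ is the barycenter of a laminate $\nu$ supported on $\iota(K)$. So $X$ lies in the image $L$ of $\iota$, and $\nu$ is a weak\* limit of finite laminates $\nu_m$ supported in a closed ball $D$ (see [22]).

Let $f$ be bi-convex, regarded as a function on $L$. Let $\varphi$ be a mollification of $f$, which is smooth and bi-convex. Write $P$ for the orthogonal projection onto $L$. For $\delta>0$, put
$$\Phi_c(Z)=\varphi(PZ)+\delta|Z|^2+c\,|Z-PZ|^2 .$$

We claim that, for some $c$, the function $\Phi_c$ is convex along all rank-one segments in $D$. Otherwise, for each $c\in\mathbb N$ there are $Z_c\in D$ and a unit rank-one matrix $E_c$ with
$$\nabla^2\varphi(PZ_c)[PE_c,PE_c]+2\delta+2c\,|E_c-PE_c|^2<0.$$
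The first term is bounded, so $|E_c-PE_c|\to0$. A subsequence converges to some $Z\in D$ and a unit rank-one matrix $E\in L$ with $\nabla^2\varphi(PZ)[E,E]\le-2\delta$. But $E$ is a pure $u$-direction or a pure $v$-direction, contradicting bi-convexity.

Fix such a $c$. All intermediate points in the construction of $\nu_m$ are means of points of $D$, and so lie in $D$. Thus $\Phi_c$ satisfies Jensen's inequality for each $\nu_m$. In the limit,
$$\Phi_c(X)\le\int\Phi_c\,d\nu.$$
The penalty term vanishes at $X$ and on the support of $\nu$. Letting $\delta\to0$, and then $\varphi\to f$ locally uniformly, gives
$$f(X)\le\int f\,d\nu\le\max_{\iota(K)}f.$$
Hence $X\in\iota(K^{bc})$. ∎
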